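\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\allowdisplaybreaks

\begin{document}
\title{Endpoint Calder\'on--Zygmund estimates for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p,q<\infty$ and $sp<p-1$. We show that $(-\Delta)^s_pu$ is locally in $L^q$ if and only if a square function of $u$ of order $sp/(p-1)$ is locally in $L^q$. As a consequence, the Calder\'on--Zygmund estimate of Diening and Nowak holds at the limiting differentiability $sp/(p-1)$ exactly when $q\ge2$. The estimate persists for possibly discontinuous coefficients satisfying a Carleson condition. It can fail for continuous coefficients, and the square Dini condition is the precise threshold.
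\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
This paper concerns the interior regularity of solutions to
\begin{equation}\label{eq}
(-\Delta)^s_{p,A}u(x):=\mathrm{p.v.}\int_{\R^n}A(x,y)\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy=f(x)
\end{equation}
in a bounded domain $\Omega\subset\R^n$. For $p\ge2$ and coefficients that are small in BMO, Diening and Nowak \cite{DN} proved that
\begin{equation}\label{DN}
f\in L^q\implies u\in W^{t,q^\star}_\loc,\qquad q^\star=\frac{nq(p-1)}{n-(sp-t(p-1))q},
\end{equation}
whenever $s\le t<\min\{\frac{sp}{p-1},1\}$ and $1<q<\frac n{sp-t(p-1)}$. Sen and Sk \cite{SS} recently obtained the same range of $t$ for $p<2$. If $sp>p-1$, then B\"ogelein, Duzaar, Liao and Moring \cite{BDLM} reach the endpoint $t=1$ for H\"older continuous coefficients.

If $sp<p-1$, the missing endpoint is $t=\frac{sp}{p-1}$. There \eqref{DN} becomes a statement of \emph{maximal regularity}, the analogue of $\Delta u\in L^q\Rightarrow\nabla^2u\in L^q_\loc$. We settle this case for all $p\in(1,\infty)$:
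\begin{itemize}
\item We characterize the functions $u$ with $(-\Delta)^s_pu\in L^q_\loc$. Although the operator is nonlinear, they form a vector space.
\item We prove that \eqref{DN} holds at $t=\frac{sp}{p-1}$ if $q\ge2$, and fails if $q<2$.
\item We find the optimal modulus of continuity of $A$ for this result, and also admit discontinuous coefficients.
\item For data with fractional derivatives, we pass beyond $t=\frac{sp}{p-1}$.
\end{itemize}

\subsection{Setting}
Throughout, $n\ge2$, $p\in(1,\infty)$ and $0<sp<p-1$. We abbreviate
\[
\mu:=p-1,\qquad \theta:=\frac{sp}{p-1}\in(s,1),\qquad \sigma_0:=\min\{1,p-1-sp\}.
\]
We write $J(t):=|t|^{p-2}t$, $K(z):=|z|^{-n-sp}$, $dK:=K(x-y)\,dx\,dy$ and $\hat u:=u(x)-u(y)$. The class $\mathcal L_0(\Lambda)$ consists of the measurable symmetric $A$ with $\Lambda^{-1}\le A\le\Lambda$. The space $L^{\mu}_{sp}$ consists of the measurable $u$ with $\int_{\R^n}|u|^\mu(1+|y|)^{-n-sp}dy<\infty$.

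\begin{definition}[Weak solutions]
Given $f\in L^1(\Omega)$, we call $u\in W^{s,p}(\Omega)\cap L^\mu_{sp}$ a weak solution of \eqref{eq} in $\Omega$ if
\[
\mathcal E_A(u,\varphi):=\frac12\iint A\,J(\hat u)\hat\varphi\,dK=\int f\varphi\,dx\qquad\text{for all }\varphi\in C_0^\infty(\Omega).
\]
\end{definition}
By mollification, every bounded $\varphi\in W^{s,p}(\R^n)$ with compact support in $\Omega$ is then an admissible test function. We measure regularity by the \emph{square function}
\[
S_Ru(x):=\Big(\int_0^RD(u;x,r)^2\frac{dr}r\Big)^{1/2},\qquad D(u;x,r):=r^{-sp}\fint_{B_r(x)}|u(x)-u(y)|^{\mu}dy.
\]
Lower-order terms are expressed by the excess
\[
E(u;x,r):=\inf_{c\in\R}\int_{\R^n}\frac{|u(y)-c|^\mu}{(r+|x-y|)^{n+sp}}\,dy.
\]
These quantities are $\mu$-homogeneous in $u$, like the operator.

\begin{definition}[Carleson coefficients]
Let $\delta>0$ and $m\in(2,\infty)$. We call $A\in\mathcal L_0(\Lambda)$ \emph{$(\delta,m)$-Carleson} in a ball $B$ if there is a measurable $a:\R^n\to[\Lambda^{-1},\Lambda]$ such that
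$\omega_A(x,\rho):=\big(\fint_{B_\rho(x)}|A(x,y)-a(x)|^mdy\big)^{1/m}$ satisfies
\[
\fint_{B_r(z)}\Big(\int_0^r\omega_A(x,\rho)^2\frac{d\rho}\rho\Big)^{m/2}dx\le\delta^m\qquad\text{whenever }B_{2r}(z)\subset B.
\]
\end{definition}
For any given $\delta$, this holds in all sufficiently small balls if $\omega$ is nondecreasing and
\begin{equation}\label{dini}
|A(x,y)-a(x)|\le\omega(|x-y|),\qquad\int_0^1\omega(\rho)^2\frac{d\rho}\rho<\infty.
\end{equation}
The same is true in $\Omega$ if $\iint_{\Omega\times\Omega}|A(x,y)-a(x)|^m|x-y|^{-2n}dx\,dy<\infty$. For $m>n$ this covers $A=\frac12(a(x)+a(y))$ with $a\in W^{1,n}_\loc$. A discontinuous example is $a(x)=2+\sin\log\log\frac1{|x|}$ near the origin.

\subsection{Main results}
The spaces $W^{t,\kappa}$ are defined by the Gagliardo seminorm, also when $0<\kappa<1$.

\begin{theorem}[Endpoint Calder\'on--Zygmund estimates]\label{thm:main}
Let $q\in(1,\infty)$ and $\max\{q,q'\}<m<\infty$. There are $\delta,C>0$, depending only on $n,s,p,\Lambda,q,m$, with the following property. If $A\in\mathcal L_0(\Lambda)$ is $(\delta,m)$-Carleson in $B_{2R}(x_0)$ and $u$ is a weak solution of \eqref{eq} in that ball, then
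\begin{equation}\label{main}
\|S_Ru\|_{L^q(B_R(x_0))}\le C\big(\|f\|_{L^q(B_{2R}(x_0))}+R^{n/q}E(u;x_0,R)\big).
\end{equation}
If $q\ge2$, then also
\begin{equation}\label{mainW}
[u]^{p-1}_{W^{\frac{sp}{p-1},\,q(p-1)}(B_{R/8}(x_0))}\le C\big(\|f\|_{L^q(B_{2R}(x_0))}+R^{n/q}E(u;x_0,R)\big).
\end{equation}
\end{theorem}

For $A\equiv1$, the estimate \eqref{main} has a converse.

\begin{theorem}[Domain of the fractional $p$-Laplacian]\label{thm:iff}
Let $q\in(1,\infty)$ and $u\in W^{s,p}(\Omega)\cap L^\mu_{sp}$. Then
\[
(-\Delta)^s_pu\in L^q_\loc(\Omega)\iff S_1u\in L^q_\loc(\Omega).
\]
\end{theorem}

\begin{remark}[Triebel--Lizorkin spaces]
For $p=2$ this is a local form of Strichartz's description of $H^{2s,q}$ \cite{St}. For $p\ge2$, the condition on $S_1u$ says that $u$ belongs locally to $F^{\theta}_{q(p-1),\,2(p-1)}$, see \cite[Section 3.5.3]{Tr}. For Carleson coefficients, \eqref{DN} therefore follows from \eqref{main} by Sobolev embedding. We do not use these identifications.
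\end{remark}

\begin{theorem}[Beyond the endpoint]\label{thm:beyond}
Let $u$ be a weak solution of $(-\Delta)^s_pu=f$ in $\Omega$. Let $0<\sigma<\sigma_0$, $t=\frac{sp+\sigma}{p-1}$ and $1\le q<\infty$. Then
\[
f\in W^{\sigma,q}(\Omega)\implies u\in W^{t,q(p-1)}_\loc(\Omega),\qquad f\in C^\sigma(\Omega)\implies u\in C^t_\loc(\Omega).
\]
Moreover, $f\in\mathrm{BMO}(\Omega)$ implies $u\in C^\theta_\loc(\Omega)$.
\end{theorem}

The last theorem shows that \eqref{mainW} fails for $q<2$, and that the VMO assumption of \cite{DN} is insufficient at the endpoint. In fact, \eqref{dini} cannot be relaxed.

\begin{theorem}[Sharpness]\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item[(i)] There is a bounded $u\in C^\theta(\R^n)$ with $(-\Delta)^s_pu\in\bigcap_{q<\infty}L^q_\loc(\R^n)$ such that, for every ball $B$, we have $u\notin W^{\theta,\kappa}(B)$ if $0<\kappa<2(p-1)$, and $u\notin W^{t,\kappa}(B)$ if $\theta<t<1$ and $0<\kappa<\infty$.
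\item[(ii)] Let $\omega:(0,\infty)\to(0,\frac12]$ be nondecreasing with $\int_0^1\omega(\rho)^2\frac{d\rho}\rho=\infty$. There are a continuous $A\in\mathcal L_0(2)$ with $|A(x,y)-1|\le\omega(|x-y|)$ and a bounded $u\in C^\theta(\R^n)$ such that $(-\Delta)^s_{p,A}u\in\bigcap_{q<\infty}L^q_\loc(\R^n)$, but $u\notin W^{\theta,\kappa}(B)$ for every ball $B$ and every $0<\kappa<\infty$.
\end{enumerate}
\end{theorem}

\subsection{Strategy and related results}
Like \cite{DN}, we derive pointwise bounds from comparison and excess decay. Two obstacles appear at the endpoint.

First, the usual nonlocal tail decays exactly at the critical rate. We use an excess whose weight has one more order of decay, a device known from the linear theory, see e.g.\ \cite{DSV}. This requires a H\"older estimate for $(-\Delta)^s_pv=c$ that involves neither the constant $c$ nor the usual tail. We prove it by the Ishii--Lions method \cite{IL}, which Biswas and Topp \cite{BT} brought to the fractional $p$-Laplacian.

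Second, the averages of $|f|$ are not square summable over the scales. We therefore measure $f$ modulo constants in a norm of negative order. This leads to a variant of Wilson's intrinsic square function \cite{Wi}. Testing with truncations is borrowed from measure data theory, see \cite{KMS}. Our condition on $A$ is modelled on the Carleson conditions of \cite{FKP}, and we exploit it by a stopping time argument from tent space theory \cite{CMS}.

Further higher differentiability results are in \cite{BL,BK,DKLN}, and gradient potential estimates for $sp>p-1$ are in \cite{LZ}. For linear equations we refer to \cite{DK,MSY,No}. In the linear nondivergence setting, Ryu \cite{Ry} proves maximal regularity under a Dini condition and gives counterexamples with uniformly continuous kernels.

On the H\"older scale, $u\in C^\theta_\loc$ for bounded $f$ is due to \cite{BT}; see also \cite{Xi} for sharp moduli of continuity. The $C^\sigma$ statement of Theorem \ref{thm:beyond} is due to Biswas and Sen \cite{BS} when $t(p-2)<sp$. The same restriction appears for $f=0$ in \cite{BDLMS}, and Theorem \ref{thm:beyond} goes past it when $sp<p-2$.

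\subsection{An open question}
Our results do not cover $sp\ge p-1$. There the order $\frac{sp}{p-1}$ is at least one, so maximal regularity would presumably require gradient estimates as in \cite{GJS}, with a sufficiently large H\"older exponent and a weaker tail.

\section{Preliminaries}
\subsection{Notation}
Constants $C$ may depend on $n,s,p$ and on the fixed exponents and ellipticity constant of the statement at hand. We put $T_M(t):=\max\{-M,\min\{t,M\}\}$ and $\mu_0:=\min\{1,\mu\}$. The standard equivalence
\begin{equation}\label{J1}
|J(t)-J(t-w)|\asymp|w|(|t|+|w|)^{\mu-1}
\end{equation}
implies, for $0<\eta\le1$,
\begin{align}
J(t+\eta w)-J(t)&\le C\eta^{\mu_0}\big(J(t)-J(t-w)\big)\qquad(w>0),\label{J2}\\
|J(t)-J(t-w)|&\le C\big(\eta|t|^\mu+\eta^{-\mu}|w|^\mu\big).\label{J3}
\end{align}
If $u$ solves \eqref{eq}, then $r^{-\theta}u(x+r\,\cdot)$ solves the rescaled equation with datum $f(x+r\,\cdot)$. The functionals $D,S,E$, and $e,X,F$ below, are invariant under this scaling. By symmetry,
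\begin{equation}\label{pv}
\mathcal E_A(u,\varphi)=\lim_{\rho\to0}\int\varphi(x)\int_{|x-y|>\rho}A\,J(\hat u)K(x-y)\,dy\,dx.
\end{equation}

\subsection{Oscillation functionals}
For $u\in L^\mu_{sp}$, define the \emph{weak excess}
\[
X(u;x,r):=\inf_{c\in\R}\int_{\R^n}\frac{r\,|u(y)-c|^\mu}{(r+|x-y|)^{n+sp+1}}\,dy\le E(u;x,r)
\]
and $e(u;x,r):=r^{-sp}\fint_{B_r(x)}\fint_{B_r(x)}|\hat u|^\mu$. We often omit $u$ from the notation. Since $D(x,r)\le CD(x,\rho)$ for $r\le\rho\le2r$, we have
\begin{equation}\label{disc}
C^{-1}\sum_{k\ge1}D(x,2^{-k}R)^2\le S_Ru(x)^2\le C\sum_{k\ge0}D(x,2^{-k}R)^2.
\end{equation}

\begin{lemma}\label{lem:osc}
Let $\tau:=sp/2$. For almost all $x,y$ and all $r,\eps>0$, $N\ge1$,
\begin{gather}
e(x,r)\le C\min\Big\{D(x,r),\ X(x,r),\ \fint_{B_r(x)}D(z,2r)\,dz\Big\},\label{o1}\\
|u(x)-u(y)|^\mu\le Cr^{sp}\big(D(x,r)+D(y,2r)\big)\quad\text{if }|x-y|\le r,\label{o2}\\
D(x,r)\le C\sum_{l\ge0}2^{-l\tau}e(x,2^{-l}r),\label{o3}\\
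D(x,r)+\int_{|z|>r}|u(x)-u(x+z)|^\mu K(z)\,dz\le\eps S_ru(x)+C_\eps E(x,r),\label{o4}\\
S_{Nr}u(x)\le C_N\big(S_ru(x)+E(x,r)\big).\label{o5}
\end{gather}
\end{lemma}

\begin{proof}
The first two estimates follow by averaging the quasi-triangle inequality and enlarging balls.

For \eqref{o3}, let $y_l$ be independent and uniformly distributed in $B_{2^{-l}r}(x)$. Apply Minkowski's inequality in $L^{\mu/\mu_0}$ to
\[
|u(y_0)-u(x)|^{\mu_0}\le\sum_{l<L}|u(y_l)-u(y_{l+1})|^{\mu_0}+|u(y_L)-u(x)|^{\mu_0}.
\]
For almost every $x$, the norm of the last term tends to zero as $L\to\infty$. Hence $D(x,r)^{\mu_0/\mu}\le C\sum_l(2^{-lsp}e(x,2^{-l}r))^{\mu_0/\mu}$, and H\"older's inequality gives \eqref{o3}.

In \eqref{o3}, bound $e(x,2^{-l}r)$ by $C_LE(x,r)$ for $l\le L$ and by $CS_ru(x)$ for $l>L$. For large $L$ this estimates the first term in \eqref{o4}. If $c$ is optimal in $E(x,r)$, then $|u(x)-c|^\mu\le Cr^{sp}(D(x,r)+E(x,r))$, which handles the second term. Finally, for $r\le\rho\le Nr$, $D(x,\rho)$ is at most $C_N$ times the left-hand side of \eqref{o4}. This gives \eqref{o5}.
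\end{proof}

Let $t\mu=sp+\sigma$ and $r_k=2^{-k}R$. Using \eqref{o2} on each set $r_{k+1}<|x-y|\le r_k$, $k\ge2$, we obtain
\begin{equation}\label{gag}
[u]^{q\mu}_{W^{t,q\mu}(B_{R/8}(x_0))}\le C\int_{B_{R/8}(x_0)}\sum_{k\ge1}\big(r_k^{-\sigma}D(x,r_k)\big)^q\,dx.
\end{equation}

\subsection{Dyadic square functions}
We normalize dyadic grids so that cubes of generation $j$ have diameter $2^{-j}$. Let $\mathbb E_j$ denote averaging over these cubes and let $\mathbb D_j:=\mathbb E_{j+1}-\mathbb E_j$. For $1<q<\infty$ and a cube $Q$ of generation $i$, the martingale square function inequality \cite{Bu} reads
\begin{equation}\label{burk}
\|g\|_{L^q(Q)}\asymp\Big\||\mathbb E_ig|+\Big(\sum_{j\ge i}|\mathbb D_jg|^2\Big)^{1/2}\Big\|_{L^q(Q)}.
\end{equation}
Let $\M$ be the Hardy--Littlewood maximal operator and $\M_{m'}g:=(\M|g|^{m'})^{1/m'}$. If $1<m'<\min\{q,2\}$, then by \cite{FS}
\begin{equation}\label{FS}
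\Big\|\Big(\sum_k(\M_{m'}g_k)^2\Big)^{1/2}\Big\|_{L^q(\R^n)}\le C\Big\|\Big(\sum_kg_k^2\Big)^{1/2}\Big\|_{L^q(\R^n)}.
\end{equation}
We also use the one-third trick: there are $3^n$ grids and $k_0=k_0(n)$ such that every ball of radius $2^{-k}$ lies in a cube of generation $k-k_0$ of one of them.

\subsection{Preliminary regularity results}
Let $A\in\mathcal L_0(\Lambda)$, and let $W^{s,p}_0(B)$ consist of the functions in $W^{s,p}(\R^n)$ vanishing outside $B$. We need three known facts, all only qualitatively.
\begin{enumerate}
\item[(K1)] If $B\Subset B'$ are balls, $u\in W^{s,p}(B')\cap L^\mu_{sp}$ and $g\in L^\infty(B)$, then the direct method yields $v\in u+W^{s,p}_0(B)$ with $\mathcal E_A(v,\varphi)=\int g\varphi$ for all $\varphi\in W_0^{s,p}(B)$; cf.\ \cite[Proposition 2.12]{BLS}.
\item[(K2)] Weak solutions with bounded data are locally bounded \cite{DKP,Co}.
\item[(K3)] Weak solutions with bounded data lie in $C^\gamma_\loc$ for all $\gamma<\theta$ if $A\equiv1$ (\cite[Theorem 1.4]{BLS}, \cite[Theorem 1.2]{GL}), or if $p\ge2$ and $A$ is continuous near the diagonal \cite{DN}.
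\end{enumerate}

\subsection{H\"older regularity under constant data}
The next lemma is an elementary instance of the fact that weak solutions are viscosity solutions, cf.\ \cite{KKL}.

\begin{lemma}\label{lem:touch}
Let $v$ be a weak solution of $(-\Delta)^s_pv=c\in\R$ in $B_1$, and let $x_0\in B_1$. If $v(x_0+z)\le v(x_0)+M|z|$ for all small $z$, then
$\int J(v(x_0)-v(x_0+z))K(z)\,dz\le c$, and the integral converges absolutely.
\end{lemma}

\begin{proof}
Let the hypothesis hold in $B_{\rho_0}(x_0)\Subset B_1$, with $M\ge0$, and let $0<\eps<\rho<\rho_0/2$. Put $\psi(x):=v(x_0)+(M+1)|x-x_0|$ and $\varphi:=(v-\psi+\eps)_+1_{B_{\rho_0}(x_0)}$. Then $\varphi$ is supported in $\overline{B_\eps(x_0)}$, and $\int\varphi>0$ because $v$ is continuous. For $|x-y|<\rho$ we have $J(\hat v)\hat\varphi\ge J(\hat\psi)\hat\varphi$. Since $\psi$ is Lipschitz and $\mu>sp$, testing with $\varphi$ gives
\[
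c\int\varphi\ge\int\varphi(x)\Big(\int_{|x-y|\ge\rho}J(\hat v)K(x-y)\,dy-C_M\rho^{\mu-sp}\Big)dx.
\]
The inner integral is continuous in $x$. Divide by $\int\varphi$, let $\eps\to0$, and then let $\rho\to0$. The last limit is justified because the negative part of the integrand is integrable.
\end{proof}

\begin{proposition}\label{prop:hold}
Let $0<\sigma<\sigma_0$ and $\beta:=(sp+\sigma)/\mu\in(\theta,1)$. If $v$ is a weak solution of $(-\Delta)^s_pv=c\in\R$ in $B_1$, then
\[
\|v\|^\mu_{C^\beta(B_{1/4})}\le C\int_{\R^n}\frac{|v(y)|^\mu}{(1+|y|)^{n+sp+1}}\,dy,\qquad C=C(n,s,p,\sigma).
\]
\end{proposition}

\begin{proof}
By homogeneity, assume that the integral equals one. Put $\gamma:=\theta/2$, $N:=\beta+n/\mu$ and $d(x):=\frac12-|x|$. For $\eps>0$ let
\[
L:=\sup_{x\ne y\in B_{1/2}}\min\{d(x),d(y)\}^N\frac{|v(x)-v(y)|}{|x-y|^\beta+\eps|x-y|^\gamma}.
\]
It suffices to bound $L$ independently of $\eps$. Indeed, this bounds the H\"older seminorm in $B_{1/4}$, and the normalization then bounds the supremum.

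Assume $L>0$. By (K3), $L$ is attained at some $\bar x\neq\bar y$ in $B_{1/2}$ with $w:=v(\bar x)-v(\bar y)>0$. Set
\begin{gather*}
\xi:=\bar x-\bar y,\qquad\ell:=|\xi|,\qquad d:=\min\{d(\bar x),d(\bar y)\},\qquad\Phi(t):=\max\{t^\beta,t^\gamma\},\\
P(z):=v(\bar x)-v(\bar x+z),\qquad Q(z):=v(\bar y)-v(\bar y+z).
\end{gather*}
Then $L\le wd^N\ell^{-\beta}$. For $|z|\le d/2$, compare $(\bar x,\bar y)$ with the other pairs formed from $\bar x,\bar y,\bar x\pm z,\bar y\pm z$. Maximality gives
\begin{gather}
|P(z)|+|Q(z)|\le Cw\,\Phi(|z|/\ell),\label{h1}\\
\min\{P(z),-Q(-z)\}\ge w\big(1-\Phi(|\xi+z|/\ell)(1+C|z|/d)\big),\label{h2}\\
Q(z)-P(z)\le Cw|z|/d.\label{h3}
\end{gather}
Let $\kappa\in(0,\frac18)$ be a small constant, fixed below in terms of $n,s,p,\sigma$.

If $\ell\ge\kappa d$, then by \eqref{h1} we have $|P|,|Q|\le w/4$ in a ball of radius $d/C$. One of $|v(\bar x)|,|v(\bar y)|$ is at least $w/2$, so $w^\mu d^n\le C$. Hence $L\le C$.

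From now on let $\ell<\kappa d$. As $\Phi(1+t)\le1+t$ for $t\ge0$, \eqref{h2} implies
\begin{equation}\label{h4}
P(z)\ge-Cw|z|/\ell,\qquad Q(z)\le Cw|z|/\ell\qquad(|z|\le d/2).
\end{equation}
Thus Lemma \ref{lem:touch} applies to $v$ at $\bar x$ and to $-v$ at $\bar y$. Adding the two inequalities eliminates $c$:
\begin{equation}\label{h5}
\int\big(J(P)-J(Q)\big)K\,dz\le0.
\end{equation}
By \eqref{h3} and \eqref{J2}, there is $d_1=d/C\le d/2$ such that
\begin{equation}\label{h6}
J(Q)-J(P)\le(|z|/d_1)^{\mu_0}\big(J(P)-J(P-w)\big)\qquad(|z|\le d_1).
\end{equation}
Define $\chi(z):=\min\{1,(|z|/d_1)^{\mu_0}\}\min\{1,(\frac{|z|}{2\ell}-1)_+\}$. Split $J(P)-J(Q)=Y_1+Y_2$, where
\[
Y_1:=(1-\chi)(J(P)-J(Q))+\chi\,(J(P)-J(P-w)),\quad Y_2:=\chi\,(J(P-w)-J(Q)).
\]

\emph{Estimate of $Y_1$.} For $|z|\ge4\ell$ we have $Y_1\ge0$, by \eqref{h6} and the monotonicity of $J$. For $|z|<4\ell$, $Y_1$ can only be negative if $P<Q$. In that case $|P|,|Q|\le Cw|z|/\ell$ by \eqref{h4}, so \eqref{h3} and \eqref{J1} give $Y_1\ge-C\kappa^{\mu_0}(w|z|/\ell)^\mu$.

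On $B_{\eta\ell}(\pm\xi)$ with $\eta<1$ we have $\chi=0$. For $z\in B_{\eta\ell}(\xi)$, \eqref{h2} shows that both $J(P(z))+J(P(-z))$ and $-J(Q(z))-J(Q(-z))$ are at least
\[
w^\mu\Big[J\big(1-(2+\eta)^\beta(1+C\kappa)\big)+J\big(1-\eta^\gamma(1+C\kappa)\big)\Big].
\]
As $\eta,\kappa\to0$, the bracket tends to $1-(2^\beta-1)^\mu>0$. Fix $\eta$ small and let $\kappa\le\eta$. Since $K$ is even and $\mu>sp$, we obtain
\[
\int Y_1K\,dz\ge(c_0-C\kappa^{\mu_0})\,w^\mu\ell^{-sp},\qquad c_0=c_0(n,s,p,\sigma)>0.
\]

\emph{Estimate of $Y_2$.} Since $P(z)-w=Q(z+\xi)$, a change of variables gives
\begin{align*}
\Big|\int Y_2K\,dz\Big|&=\Big|\int J(Q(z))\big[(\chi K)(z-\xi)-(\chi K)(z)\big]dz\Big|\\
&\le C\ell\int_{|z|>\ell}|Q(z)|^\mu\min\{1,(|z|/d)^{\mu_0}\}\frac{dz}{|z|^{n+sp+1}}.
\end{align*}
Let $\nu:=\min\{\mu_0,\frac{1-\sigma}2\}$. By \eqref{h1}, the region $|z|\le d/2$ contributes at most
\[
Cw^\mu\ell^{-sp}(\ell/d)^\nu\int_1^\infty t^{\sigma+\nu-2}dt\le C\kappa^\nu w^\mu\ell^{-sp}.
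\]
Averaging \eqref{h1} over $B_{d/2}$ gives $|v(\bar y)|^\mu\le Cd^{-n}+Cw^\mu(d/\ell)^{sp+\sigma}$. Hence the region $|z|>d/2$ contributes at most
\[
C\ell d^{-sp-1}\big(|v(\bar y)|^\mu+d^{-n}\big)\le C\ell d^{-n-sp-1}+C\kappa^{1-\sigma}w^\mu\ell^{-sp}.
\]

For small $\kappa$, \eqref{h5} now yields $w^\mu\ell^{-sp}\le C\ell d^{-n-sp-1}$. Therefore
$L^\mu\le w^\mu d^{n+sp+\sigma}\ell^{-sp-\sigma}\le C(\ell/d)^{1-\sigma}\le C$.
\end{proof}

\section{Comparison estimates}
Fix $\alpha:=\frac{s\mu}{2p}<s$ and put $\|\varphi\|_*:=\|\varphi\|_{L^\infty}+[\varphi]_{W^{\alpha,1}(\R^n)}$. The data enter through
\[
F(f;x,r):=\inf_{c\in\R}\sup\Big\{\Big|\int_{B_1}(f(x+ry)-c)\varphi(y)\,dy\Big|:\ \|\varphi\|_*\le1,\ \varphi=0\text{ outside }B_1\Big\}.
\]
Clearly
\begin{equation}\label{Fosc}
F(f;x,r)\le C\inf_{c\in\R}\fint_{B_r(x)}|f-c|\,dy.
\end{equation}

\begin{lemma}\label{lem:trunc}
Given functions $u,v$, put $w:=u-v$, $\varphi:=T_1(w)$ and $\mathfrak d:=(J(\hat u)-J(\hat v))\hat\varphi$. Then $\mathfrak d\ge0$ and
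\begin{equation}\label{t1}
|\hat\varphi|\le C\mathfrak d^{1/p}+2\min\{|\hat u|,1\},
\end{equation}
where the last term can be dropped if $p\ge2$. If $w(y)=0$ and $0<\eta<1$, then
\begin{equation}\label{t2}
|w(x)|^\mu\le\eta^\mu(1+|\hat u|)^\mu+C_\eta\mathfrak d.
\end{equation}
\end{lemma}

\begin{proof}
The number $\hat\varphi$ lies between $0$ and $\hat w$. Monotonicity and \eqref{J1} give
\[
\mathfrak d\ge(J(\hat u)-J(\hat u-\hat\varphi))\hat\varphi\ge C^{-1}|\hat\varphi|^2(|\hat u|+|\hat\varphi|)^{p-2}.
\]
Thus $|\hat\varphi|^p\le C\mathfrak d$ if $p\ge2$ or $|\hat u|\le|\hat\varphi|$. Otherwise $|\hat\varphi|\le\min\{|\hat u|,2\}$.

If $w(y)=0$, then $\mathfrak d\asymp|w(x)|(|\hat u|+|w(x)|)^{\mu-1}\min\{|w(x)|,1\}$. This is at least $|w(x)|^\mu/C_\eta$ when $|w(x)|\ge\eta(1+|\hat u|)$.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $u$ be a weak solution of $(-\Delta)^s_pu=f$ in $B_1$ and let $\eps>0$. There are $c\in\R$ and a weak solution $v\in u+W^{s,p}_0(B_{1/4})$ of $(-\Delta)^s_pv=c$ in $B_{1/4}$ such that
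\[
\int_{\R^n}|u-v|^\mu dx\le\eps X(u;0,1)+C_\eps F(f;0,1).
\]
\end{proposition}

\begin{proof}
By homogeneity, it suffices to find $\delta=\delta(n,s,p,\eps)\in(0,1)$ such that $X(u;0,1)\le1$ and $F(f;0,1)\le\delta$ imply $\int|u-v|^\mu\le\eps$. Subtract a constant from $u$ and choose $c$ so that
\[
\int\frac{|u|^\mu\,dy}{(1+|y|)^{n+sp+1}}\le2,\qquad\Big|\int(f-c)\varphi\Big|\le2\delta\|\varphi\|_*\quad\text{if }\varphi=0\text{ outside }B_1.
\]

\emph{Step 1.} If $p<2$, we claim that
\begin{equation}\label{c1}
\iint_{B_{1/2}\times B_{1/2}}\frac{\min\{|\hat u|,1\}}{|x-y|^{n+\alpha}}\,dx\,dy\le C.
\end{equation}
Here $sp<\mu<1$, so $\iint_{B_1\times B_1}|\hat u|^\mu|x-y|\,dK\le C$. Put $\Gamma:=\int_{|y|>1}J(-u(y))K(y)\,dy$. Since $J$ is $\mu$-H\"older continuous, for $x\in B_{3/4}$ we have
\[
\Big|\int_{|y|>1}J(\hat u)K(x-y)\,dy-\Gamma\Big|\le C(1+|u(x)|^\mu).
\]
Thus every admissible $\varphi$ vanishing outside $B_{3/4}$ satisfies
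\[
\Big|\frac12\iint_{B_1\times B_1}J(\hat u)\hat\varphi\,dK-(c-\Gamma)\int\varphi\Big|\le C\|\varphi\|_*.
\]
Fix a Lipschitz function $\zeta$ with $1_{B_{1/2}}\le\zeta\le1_{B_{3/4}}$. The choice $\varphi=\zeta$ gives $|c-\Gamma|\le C$.

Next take $\varphi=\zeta\psi$ with $\psi:=T_M(u)/M$ and $M\ge1$, so that $\hat\varphi=\zeta(x)\hat\psi+\psi(y)\hat\zeta$. Let
\[
I:=\iint_{B_1\times B_1}\zeta(x)J(\hat u)\hat\psi\,dK\ge M^\mu\iint_{B_1\times B_1}\zeta(x)|\hat\psi|^pdK.
\]
Since $\alpha<s$, H\"older's inequality gives $\|\varphi\|_*\le C+CI^{1/p}$. Hence $I\le C+CI^{1/p}$, so that $I\le C$ and $[T_M(u)]^p_{W^{s,p}(B_{1/2})}\le CM$. Moreover, $|B_1\cap\{|u|>M\}|\le CM^{-\mu}$. The part of \eqref{c1} with $2^{-k-1}<|x-y|\le2^{-k}$ is therefore at most $C2^{k\alpha}(2^{-ks}M^{1/p}+M^{-\mu})$. For $M=2^{ks}$ this is at most $C2^{-k\alpha}$, and \eqref{c1} follows.

\emph{Step 2.} Let $p>1$ be arbitrary and take $v$ from (K1). With the notation of Lemma \ref{lem:trunc}, put $I':=\iint\mathfrak d\,dK<\infty$. Since $\varphi=T_1(w)$ vanishes outside $B_{1/4}$, \eqref{t1}, \eqref{c1} and H\"older's inequality give $\|\varphi\|_*\le C+C(I')^{1/p}$. Testing both equations with $\varphi$ gives $I'=2\int(f-c)\varphi\le4\delta\|\varphi\|_*$. Thus $I'\le C\delta$.

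Integrating \eqref{t2} over $x\in B_{1/4}$ and $y\in B_1\setminus B_{1/2}$ yields $\int|w|^\mu\le C\eta^\mu+C_\eta\delta$. Choose first $\eta$ and then $\delta$ small.
\end{proof}

\section{Pointwise estimates for square functions}
\begin{lemma}[Excess decay]\label{lem:decay}
For $0<\sigma<\sigma_0$ there are $\rho\in\{2^{-N}:N\ge1\}$ and $C$, depending only on $n,s,p,\sigma$, such that every weak solution of $(-\Delta)^s_pu=f$ in $B_r(x)$ satisfies
\[
X(u;x,\rho r)\le\rho^\sigma X(u;x,r)+CF(f;x,r).
\]
\end{lemma}

\begin{proof}
By scaling, let $B_r(x)=B_1$. Fix $\sigma_1\in(\sigma,\sigma_0)$, let $\beta:=(sp+\sigma_1)/\mu$, and take $v$ from Proposition \ref{prop:comp}. If $c'$ is optimal in $X(v;0,1)$, the rescaled Proposition \ref{prop:hold} gives $\|v-c'\|^\mu_{C^\beta(B_{1/16})}\le CX(v;0,1)$. Using the constant $v(0)$ in $X(v;0,\rho)$, and $\sigma_1<1$, we get
\[
X(v;0,\rho)\le C\Big(\int_{B_{1/16}}\frac{\rho|y|^{sp+\sigma_1}\,dy}{(\rho+|y|)^{n+sp+1}}+\rho\Big)X(v;0,1)\le C\rho^{\sigma_1}X(v;0,1).
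\]
Consequently,
\begin{align*}
X(u;0,\rho)&\le C\rho^{\sigma_1}X(u;0,1)+C\rho^{-n-sp}\int|u-v|^\mu dx\\
&\le C(\rho^{\sigma_1}+\eps\rho^{-n-sp})X(u;0,1)+C_{\eps,\rho}F(f;0,1).
\end{align*}
Choose first $\rho$ and then $\eps$ small.
\end{proof}

\begin{theorem}[Pointwise bounds]\label{thm:pw}
Let $u$ be a weak solution of $(-\Delta)^s_pu=f$ in $\Omega$, $0\le\sigma<\sigma_0$ and $1\le\kappa\le\infty$. For almost every $x$ with $B_R(x)\subset\Omega$, and $r_k:=2^{-k}R$,
\[
\big\|\big(r_k^{-\sigma}D(u;x,r_k)\big)_{k\ge0}\big\|_{\ell^\kappa}\le CR^{-\sigma}X(u;x,R)+C\big\|\big(r_k^{-\sigma}F(f;x,r_k)\big)_{k\ge0}\big\|_{\ell^\kappa},
\]
where $C=C(n,s,p,\sigma)$.
\end{theorem}

\begin{proof}
Iterate Lemma \ref{lem:decay} with an exponent $\sigma_1\in(\sigma,\sigma_0)$, and use $X(x,r/2)\le CX(x,r)$ for the intermediate radii. This gives
\[
X(x,r_k)\le C2^{-k\sigma_1}X(x,R)+C\sum_{j=0}^k2^{-(k-j)\sigma_1}F(f;x,r_j).
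\]
By \eqref{o3} and \eqref{o1}, $D(x,r_k)\le C\sum_{l\ge0}2^{-l\tau}X(x,r_{k+l})$. Multiply both inequalities by $r_k^{-\sigma}$ and apply Young's convolution inequality.
\end{proof}

\begin{lemma}\label{lem:wilson}
For $1<q<\infty$ we have
$\big\|\big(\sum_{k\ge0}F(f;\cdot,2^{-k})^2\big)^{1/2}\big\|_{L^q(\R^n)}\le C\|f\|_{L^q(\R^n)}$.
\end{lemma}

\begin{proof}
Fix $m$ with $1<m'<\min\{q,2\}$. Let $\varphi$ be as in the definition of $F$ and put $\psi:=\varphi(2^k(\cdot-x))$. Choose a cube $Q\supset B_{2^{-k}}(x)$ of generation $i=k-k_0$ from one of the $3^n$ grids. For $j\ge i$ we have $|\mathbb D_j\psi|\le2$ and
$\fint_Q|\mathbb D_j\psi|\le\fint_Q|\psi-\mathbb E_j\psi|\le C2^{-(j-i)\alpha}$. By H\"older's inequality,
\[
\Big|\fint_Q(f-\mathbb E_if)\psi\Big|=\Big|\sum_{j\ge i}\fint_Q\mathbb D_jf\,\mathbb D_j\psi\Big|\le C\sum_{l\ge0}2^{-l\alpha/m}\M_{m'}(\mathbb D_{k-k_0+l}f)(x).
\]
Since $\mathbb E_if$ is constant on $Q$, the right-hand side, summed over the grids, bounds $F(f;x,2^{-k})$ up to a constant. Now apply \eqref{FS} and \eqref{burk} for each $l$.
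\end{proof}

Theorem \ref{thm:pw} with $\sigma=0$ and $\kappa=2$, together with \eqref{disc} and the rescaled Lemma \ref{lem:wilson} for $f1_{B_{2r}(z)}$, proves \eqref{main} for $A\equiv1$. That is, if $(-\Delta)^s_pu=f$ in $B_{2r}(z)$, then
\begin{equation}\label{const}
\|S_ru\|_{L^q(B_r(z))}\le C\big(\|f\|_{L^q(B_{2r}(z))}+r^{n/q}E(u;z,r)\big).
\end{equation}

\section{Endpoint regularity estimates}
\subsection{Carleson coefficients}
\begin{lemma}\label{lem:carl}
Let $q,m$ be as in Theorem \ref{thm:main}, let $A$ be $(\delta,m)$-Carleson in $B_{8r}(z)$, and let $u\in L^\mu_{sp}$. Then
$\mathcal R_ru(x):=\int_{B_r(x)}|A(x,y)-a(x)|\,|\hat u|^\mu K(x-y)\,dy$ satisfies
\[
\|\mathcal R_ru\|_{L^q(B_{2r}(z))}\le\eps_0(\delta)\|S_{4r}u\|_{L^q(B_{5r}(z))}.
\]
The function $\eps_0$ depends only on $n,s,p,\Lambda,q,m$, and $\eps_0(\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $B_r(z)=B_1$ and assume that the right-hand side is finite. Let $U$ be the union of the cubes of generation $0$ that meet $B_2$. For a cube $Q\subset U$ of generation $k\ge0$, let $B_Q\subset B_5$ be the concentric ball of radius $2^{1-k}$, and set
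\[
h_k:=\Big(\fint_{B_Q}D(y,2^{1-k})^{m'}dy\Big)^{1/m'}\text{ on }Q,\qquad h:=\Big(\sum_{k\ge0}h_k^2\Big)^{1/2}.
\]
By \eqref{FS} and \eqref{disc}, $\|h\|_{L^q(U)}\le C\|S_4u\|_{L^q(B_5)}$. Write $\omega_k:=\omega_A(\cdot,2^{-k})$. Split $B_1(x)$ into annuli, use \eqref{o2} and H\"older's inequality, and then \eqref{o3} and \eqref{o1}. On $U$ this gives
\begin{equation}\label{R1}
\mathcal R_1u\le C\sum_{k\ge0}\omega_k\big(D(\cdot,2^{-k})+h_k\big)\le C\sum_{l\ge0}2^{-l\tau}\sum_{k\ge0}\omega_kh_{k+l}.
\end{equation}

Fix $l$ and put $W_i:=(\sum_{k\ge(i-l)_+}\omega_k^2)^{1/2}$. For $Q\subset U$ of generation $i$,
\[
\Big(\fint_QW_i^m\Big)^{1/m}\le\delta_l:=C\min\{2^{ln/m}\delta,\ \delta+\Lambda l\}.
\]
The first bound follows from the Carleson condition on $B_{Q'}$, where $Q'\supset Q$ has generation $(i-l)_+$. The second follows from the condition on $B_Q$ and $\omega_k\le\Lambda$.

For $\nu\in\mathbb Z$, let $t_\nu(x)$ be the first $i$ with $\sum_{j\le i}h_j(x)^2>4^\nu$. The set $\{t_\nu=i\}$ is a union of cubes of generation $i$, and $\{t_\nu<\infty\}=\{h>2^\nu\}$. The Cauchy--Schwarz inequality on each range $t_\nu\le k+l<t_{\nu+1}$ gives
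\[
\sum_k\omega_kh_{k+l}\le\sum_\nu2^{\nu+1}W_{t_\nu}1_{\{h>2^\nu\}}.
\]
For $g\ge0$ and $Q$ of generation $i$, H\"older's inequality gives $\int_QgW_i\le C\delta_l\int_Q\M_{m'}g$. Since $m'<q'$, it follows that
\[
\int_Ug\sum_k\omega_kh_{k+l}\le C\delta_l\int_Uh\,\M_{m'}g\le C\delta_l\|h\|_{L^q(U)}\|g\|_{L^{q'}}.
\]
By duality and \eqref{R1}, the lemma holds with $\eps_0(\delta)=C\sum_l2^{-l\tau}\delta_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $f\in L^q$.

\emph{Step 1: a priori estimate.} Suppose that $u$ solves \eqref{eq} in $B_2$ with bounded $f$, and that $A$ is $(2\delta,m)$-Carleson in $B_2$. Suppose also that $a$ is Lipschitz and $A(x,y)=\frac12(a(x)+a(y))$ for small $|x-y|$. We claim that, for small $\delta$,
\begin{equation}\label{apriori}
\|S_{1/16}u\|_{L^q(B_{1/16})}\le C\big(\|f\|_{L^q(B_1)}+E(u;0,1)\big),
\end{equation}
with $C$ independent of these qualitative assumptions.

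We have $|A(x,y)-a(x)|\le M|x-y|$ for some $M$. Hence $\int|A-a(x)||\hat u|^\mu K\,dy$ is locally bounded in $B_2$. For $p<2$ this follows from (K2) and $sp<1$, and for $p\ge2$ from (K3) with $\gamma\mu>sp-1$. Testing with $\varphi/a$ and using \eqref{pv}, we find
\[
(-\Delta)^s_pu=\tilde f:=\frac1{a(x)}\Big(f(x)-\int(A(x,y)-a(x))J(\hat u)K(x-y)\,dy\Big)\in L^\infty(B_1).
\]
Let $B_{16r}(z)\subset B_1$, and note that $E(u;z,r)\le Cr^{-n-sp}E(u;0,1)$. Apply \eqref{const} with the datum $\tilde f$. Estimate $\tilde f$ by Lemma \ref{lem:carl} and \eqref{o4}, and then use \eqref{o5}. For any $\eps\in(0,1)$ this gives
\begin{align*}
\|S_ru\|_{L^q(B_r(z))}&\le C(\eps_0(2\delta)+\eps)\|S_{r/2}u\|_{L^q(B_{5r}(z))}\\
&\quad+C\|f\|_{L^q(B_1)}+C_\eps r^{-n-sp}E(u;0,1).
\end{align*}
We absorb the first term by Simon's covering argument \cite{Si}. Let $\Theta$ be the supremum of $r^{n+sp}\|S_ru\|_{L^q(B_r(z))}$ over all $B_{16r}(z)\subset B_1$. It is finite by \eqref{const}, because $\tilde f$ is bounded. Cover $B_{5r}(z)$ by $C(n)$ balls $B_{r/2}(z_i)$ with $z_i\in B_{5r}(z)$. These satisfy $B_{8r}(z_i)\subset B_1$. Therefore
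\[
\Theta\le C(\eps_0(2\delta)+\eps)\Theta+C\|f\|_{L^q(B_1)}+C_\eps E(u;0,1).
\]
Fixing $\eps$ and $\delta$ small proves \eqref{apriori}.

\emph{Step 2: approximation.} Now let $u$ solve \eqref{eq} in $B_4$, and let $A$ be $(\delta,m)$-Carleson there. With a standard mollifier $\phi_\eps$, put $a_\eps:=a*\phi_\eps$ and
\[
A_\eps(x,y):=\begin{cases}\int A(x-h,y-h)\phi_\eps(h)\,dh&\text{if }|x-y|\ge\eps^2,\\ \frac12(a_\eps(x)+a_\eps(y))&\text{otherwise.}\end{cases}
\]
Then $A_\eps\in\mathcal L_0(\Lambda)$, and $A_\eps\to A$ almost everywhere along a sequence $\eps\to0$. With respect to $a_\eps$,
\[
\omega_{A_\eps}(\cdot,\rho)\le\omega_A(\cdot,\rho)*\phi_\eps+C\eps\min\{\rho/\eps^2,(\eps^2/\rho)^{n/m}\}.
\]
By Minkowski's inequality, $A_\eps$ is $(2\delta,m)$-Carleson in $B_2$ for small $\eps$. Let $u_\eps\in u+W^{s,p}_0(B_2)$ solve $(-\Delta)^s_{p,A_\eps}u_\eps=T_{1/\eps}(f)$ in $B_2$. Step 1 applies to $u_\eps$.

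Use Lemma \ref{lem:trunc} with $v=u_\eps$ and put $I_\eps:=\iint\mathfrak d\,dK$. Testing both equations with $\varphi$ gives
\[
\frac{I_\eps}{2\Lambda}\le\mathcal E_{A_\eps-A}(u,\varphi)+\int(f-T_{1/\eps}(f))\varphi\le o(1)\big(1+[\varphi]_{W^{s,p}(B_3)}\big).
\]
Here we used H\"older's inequality on $B_3\times B_3$, the bound $|\varphi|\le1_{B_2}$ elsewhere, and dominated convergence. By \eqref{t1}, $[\varphi]_{W^{s,p}(B_3)}\le CI_\eps^{1/p}+2[u]_{W^{s,p}(B_3)}$. Hence $I_\eps\to0$.

Integrating \eqref{t2} over $B_2\times(B_4\setminus B_3)$ shows that $\int|u-u_\eps|^\mu\to0$. Thus $E(u_\eps;0,1)\le CE(u;0,1)+o(1)$, and $u_\eps\to u$ almost everywhere along a subsequence. By Fatou's lemma, \eqref{apriori} holds for $u$.

\emph{Step 3: conclusion.} Apply the rescaled Step 2 in $B_R(z)$ for $z\in B_R(x_0)$, and cover $B_R(x_0)$ by $C(n)$ of the balls $B_{R/64}(z)$. Together with \eqref{o5}, this proves \eqref{main}. If $q\ge2$, then $\ell^2\subset\ell^q$, so \eqref{mainW} follows from \eqref{main}, \eqref{disc} and \eqref{gag} with $\sigma=0$.
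\end{proof}

\subsection{Regular data}
\begin{proof}[Proof of Theorem \ref{thm:beyond}]
Let $B_{2R}(x_0)\subset\Omega$ and $r_k=2^{-k}R$. By \eqref{Fosc} with $c=f(x)$ and Jensen's inequality,
\[
\int_{B_R(x_0)}\sum_{k\ge0}\big(r_k^{-\sigma}F(f;x,r_k)\big)^qdx\le C[f]^q_{W^{\sigma,q}(\Omega)}.
\]
The first implication now follows from Theorem \ref{thm:pw} with $\kappa=q$ and \eqref{gag}. If $f\in C^\sigma$, or if $f\in\mathrm{BMO}$ and $\sigma=0$, then $r^{-\sigma}F(f;x,r)$ is bounded by \eqref{Fosc}. Theorem \ref{thm:pw} with $\kappa=\infty$ and \eqref{o2} give the remaining assertions.
\end{proof}

\subsection{The converse estimate}
Put $D_k:=D(u;\cdot,2^{-k})$ and
\[
g_k(x):=\int_{2^{-k-1}<|z|\le2^{-k}}J(u(x)-u(x+z))K(z)\,dz.
\]

\begin{lemma}[Almost orthogonality]\label{lem:orth}
Let $Q_0$ be a cube of generation $j_0$ and $U$ its $2^{-j_0}$-neighbourhood. Let $m\in(1,\infty)$ and $\eps_1:=\min\{s,1/m\}$. For $j,k\ge j_0$, almost everywhere in $Q_0$,
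\[
|\mathbb D_jg_k|\le C2^{-\eps_1|j-k|}\M_{m'}\big((D_j+D_k)1_U\big),\quad|\mathbb E_{j_0}g_k|\le C2^{-\eps_1(k-j_0)}\M_{m'}(D_k1_U).
\]
\end{lemma}

\begin{proof}
Let $Q\subset Q_0$ have generation $i\le k$. By antisymmetry, pairs with both points in $Q$ do not contribute to $\int_Qg_k$. Hence, for $x\in Q$,
\[
\Big|\fint_Qg_k\Big|\le\frac C{|Q|}\int_{Q\cap\{\operatorname{dist}(\cdot,\partial Q)\le2^{-k}\}}D_k\le C2^{-(k-i)/m}\M_{m'}(D_k1_U)(x).
\]
This proves the second estimate, and the first one for $j<k$. For $j\ge k$, \eqref{J3} gives
\begin{align*}
|\mathbb D_jg_k(x)|&\le C\fint_{|h|<2^{-j}}|g_k(x+h)-g_k(x)|\,dh\\
&\le C\eta D_k(x)+C\eta^{-\mu}2^{-(j-k)sp}\Big(D_j(x)+\fint_{B_{2^{-k}}(x)}D_j\Big).
\end{align*}
Choose $\eta=2^{-(j-k)s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
The forward implication follows from \eqref{const} and \eqref{o5}.

Conversely, let $S_1u\in L^q_\loc(\Omega)$. After translating the grid, a given point of $\Omega$ is the centre of a cube $Q_0$ of generation $j_0\ge1$ with $U\Subset\Omega$. Take $m'<\min\{q,2\}$. Then \eqref{burk}, Lemma \ref{lem:orth}, Young's inequality, \eqref{FS} and \eqref{disc} give
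\[
\sup_N\Big\|\sum_{k=j_0}^Ng_k\Big\|_{L^q(Q_0)}\le C\|S_1u\|_{L^q(U)}.
\]
The contribution of $|z|>2^{-j_0}$ to the operator lies in $L^q(Q_0)$ by \eqref{o4}. By \eqref{pv} and weak compactness, $(-\Delta)^s_pu\in L^q(Q_0)$.
\end{proof}

\section{Counterexamples}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Call a sequence $(b_i)_{i\ge0}\subset(0,1]$ \emph{admissible} if $\frac12\le b_{i+1}/b_i\le2$. Every nonzero sequence $(c_i)\in\ell^{2\mu}$ with values in $[0,1]$ has the admissible majorant $\sup_j2^{-|i-j|}c_j$, which again lies in $\ell^{2\mu}$. For admissible $b$ and $\lambda=2^N$, consider the lacunary series
\[
u(x):=\sum_{i\ge0}b_i\lambda^{-i\theta}\sin(\lambda^ix_1).
\]
Let $\mathcal A_i:=\{\lambda^{-i}/2<|z|<\lambda^{-i}\}$. By compactness, there is $c=c(n)>0$ such that, for every $\vartheta\in\R$, we have $|\sin(\vartheta+z_1)-\sin\vartheta|\ge2c$ on at least half of $\mathcal A_0$. For $|z|\le\lambda^{-i}$, the terms with index different from $i$ contribute at most
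\[
b_i\lambda^{-i\theta}\sum_{l\ge1}2^l\big(\lambda^{-l(1-\theta)}+2\lambda^{-l\theta}\big)
\]
to $|u(x+z)-u(x)|$. Fix $N$ so large that this sum over $l$ is at most $c$, and that $\mu/N\le\frac12\min\{s,\frac12\}$. Then, for every $x$,
\begin{equation}\label{lac}
\begin{aligned}
|u(x+z)-u(x)|&\le2b_i\lambda^{-i\theta}&&\text{for }|z|\le\lambda^{-i},\\
|u(x+z)-u(x)|&\ge c\,b_i\lambda^{-i\theta}&&\text{on at least half of }\mathcal A_i.
\end{aligned}
\end{equation}
In particular, $\|u\|_{C^\theta(\R^n)}\le C$ uniformly in $b$, so $u\in W^{s,p}_\loc\cap L^\mu_{sp}$. For every ball $B$, the lower bound gives
\begin{equation}\label{nec}
u\in W^{t,\kappa}(B)\implies\sum_i\big(b_i\lambda^{i(t-\theta)}\big)^\kappa<\infty.
\end{equation}

Let $G_i:=\sum_{k=iN}^{iN+N-1}g_k$. By \eqref{lac}, $D_k\le Cb^\mu_{\lfloor k/N\rfloor}$, and hence $|G_i|\le C$. Admissibility gives $D_j\le C2^{\mu|j-k|/N}b^\mu_{\lfloor k/N\rfloor}$. Lemma \ref{lem:orth} with $m=2$ thus yields $|\mathbb D_jg_k|\le C2^{-\eps_1|j-k|/2}b^\mu_{\lfloor k/N\rfloor}$. By \eqref{burk}, for every finite set $I$, every cube $Q_0$ of generation $0$ and every $q<\infty$,
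\begin{equation}\label{sumG}
\Big\|\sum_{i\in I}G_i\Big\|_{L^q(Q_0)}\le C_q\Big(\sum_{i\in I}b_i^{2\mu}\Big)^{1/2}.
\end{equation}

\emph{Proof of (i).} Choose an admissible $b\in\ell^{2\mu}$ that lies in no $\ell^\kappa$ with $\kappa<2\mu$. The assertions follow from \eqref{sumG}, \eqref{pv} and \eqref{nec}.

\emph{Proof of (ii).} We insert sparse modes of full size and cancel their contribution by means of the coefficient.

The numbers $\omega_i:=\omega(\lambda^{-i}/2)$ are not square summable. Hence there is an admissible $\bar b\in\ell^{2\mu}$ with $\sum\omega_i\bar b_i^\mu=\infty$. We inductively choose intervals of integers $I_1<I_1'<I_2<I_2'<\cdots$ such that
\[
\sum_{i\in I_l}\omega_i\bar b_i^\mu\ge C_1l^2,\qquad I_l'=[i_l-l,i_l+l].
\]
The constant $C_1$ and the numbers $i_l$ are specified below. Since $\lambda^{1-\theta}>2$, we may start so late that $c\bar b_i\lambda^{-i\theta}\ge\lambda^{-i}$ for $i\ge\min I_1$. The sequence
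$b_i:=\max\{\bar b_i,\sup_l2^{-|i-i_l|}\}$ is admissible and satisfies
\begin{equation}\label{off}
b_{i_l}=1,\qquad\sum_{i\notin\bigcup_lI_l'}b_i^{2\mu}<\infty.
\end{equation}
By \eqref{nec}, the corresponding $u$ lies in no $W^{\theta,\kappa}(B)$.

Choose a continuous radial $\chi_l$, compactly supported in $\bigcup_{i\in I_l}\mathcal A_i$, such that for $i\in I_l$ we have $0\le\chi_l\le\omega_i$ on $\mathcal A_i$ and $\chi_l=\omega_i$ on three quarters of $\mathcal A_i$. Define
\[
\Sigma_l(x,y):=\chi_l(x-y)\,T_1\Big(\frac{u(x)-u(y)}{|x-y|}\Big),\qquad Z_l(x):=\int\Sigma_l(x,y)J(\hat u)K(x-y)\,dy.
\]
The integrand is nonnegative, and \eqref{lac} gives $Z_l\ge C_1l^2/C$. Put $H_l:=\sum_{i\in I_l'}G_i$, so that $|H_l|\le Cl$, and
\[
V_l(x,y):=\frac{H_l(x)\Sigma_l(x,y)}{Z_l(x)},\qquad A(x,y):=1-\sum_l\big(V_l(x,y)+V_l(y,x)\big).
\]
For large $C_1$ we have $|V_l|\le\omega(|x-y|)/(2l)$. The summands are continuous and have disjoint supports, so the series converges uniformly. Hence $A$ is continuous and symmetric, and $|A(x,y)-1|\le\omega(|x-y|)$.

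By construction, $\int V_l(x,y)J(\hat u)K(x-y)\,dy=H_l(x)$. The transposed term produces the error
\[
\mathfrak r_l(x):=\int H_l(y)\psi_{l,x}(y)\,dy,\qquad\psi_{l,x}(y):=\frac{\Sigma_l(y,x)J(u(x)-u(y))K(x-y)}{Z_l(y)}.
\]
The functions $\psi_{l,x}$ are supported in $B_1(x)$. The $C^\theta$ bound on $u$ and the lower bound on $Z_l$ are uniform over all admissible $b\ge\bar b$. Therefore the $\psi_{l,x}$ have a modulus of continuity $\varpi_l$ that is determined once $\chi_l$ is fixed, independently of $x$ and of $i_l,i_{l+1},\dots$. Writing out $H_l$ and symmetrizing gives
$|\mathfrak r_l|\le Cl\,\varpi_l(\lambda^{l-i_l})$. We choose $i_l$ so large that this is at most $2^{-l}$.

For $\rho_l:=\lambda^{-i_l-l-1}$ we arrive at
\[
\int_{|x-y|>\rho_l}AJ(\hat u)K\,dy=\int_{|x-y|>1}J(\hat u)K\,dy+\sum_{\substack{i\le i_l+l\\ i\notin\bigcup_jI'_j}}G_i(x)-\sum_{j\le l}\mathfrak r_j(x).
\]
By \eqref{sumG} and \eqref{off}, the right-hand side is bounded in $L^q_\loc$ uniformly in $l$, for each $q<\infty$. By \eqref{pv}, $(-\Delta)^s_{p,A}u\in L^q_\loc(\R^n)$.
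\end{proof}

\end{document}
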